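# K-moduli spaces of del Pezzo surfaces and points on the projective line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, up to finitely many exceptions, the varieties that occur as connected components of K-moduli spaces of klt del Pezzo surfaces of arbitrary volume. They are finite quotients of GIT quotients of $(\mathbb P^1)^k$ by $\mathrm{PGL}_2$ or $\mathbb G_m$, and the exceptions have dimension less than $160$. In particular, only finitely many varieties of each dimension occur. The GIT description is modular: it records the singular fibers of a canonical conic bundle.

## 1. Introduction

K-polystability is the algebraic condition for a Fano variety to carry a Kähler–Einstein metric. By the work of many authors, presented in [Xu25], K-polystable Fano varieties of fixed dimension and volume are parameterized by a projective scheme, the K-moduli space. Its construction says little about which varieties arise in this way.

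This question is already open for surfaces. The components containing smooth del Pezzo surfaces were described in [MM93, OSS16]. There are infinitely many others, because the volume of a singular del Pezzo surface can be arbitrarily small, and they have been studied one family at a time. Petracci [Pet21] found a component which is a rational curve. Liu and Petracci [LP22] related the hypersurfaces of degree $2a$ in $\mathbb P(1,1,a,a)$ to GIT of binary forms. Kim, Liu and Wang [KLW24] proved that the K-moduli space of hypersurfaces of degree $2(n+3)$ in $\mathbb P(1,2,n+2,n+3)$ is a GIT quotient by a torus.

In this paper we show that the last two results exhibit the only two general patterns.

**Theorem 1.1.** *There is a finite set $\mathfrak E$ of projective varieties of dimension less than $160$ with the following property. Let $M$ be a connected component of the K-moduli space of klt del Pezzo surfaces of any volume. Then either $M$ is isomorphic to a member of $\mathfrak E$, or*
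$$M\cong\big((\mathbb P^1)^k/\!\!/_L\,G\big)/W,$$
*where $G$ is $\mathrm{PGL}_2$ or $\mathbb G_m$ acting diagonally, $L$ is an ample linearization, and $W$ is a finite group. In particular, the components of any given dimension fall into finitely many isomorphism classes.*

The proof divides surfaces into two classes. Let $\pi\colon Y\to X$ be the minimal resolution of a klt del Pezzo surface. A *ruling* is a morphism $f\colon Y\to\mathbb P^1$ with general fiber $F\cong\mathbb P^1$. We call $f$, and also $X$, *thin* if
$$K_X^2>9\,(\pi^*K_X\cdot F)^2.$$

If $X$ is thin and K-semistable, we will see that the horizontal exceptional curves are either two disjoint sections (*type A*) or one bisection (*type D*). A point of $\mathbb P^1$ is *degenerate* if its fiber is singular and, in type D, it is not a branch point of the bisection. It is *nodal* if moreover its fiber consists of two $(-1)$-curves.

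We first describe the K-moduli space in the thin case.

**Theorem 1.2.** *Let $\mathcal M$ be a connected component of the K-moduli stack containing a thin surface, with good moduli space $M$. Then all its members are thin, of the same type. Suppose that a general member has $k$ degenerate points, of which $l$ are nodal. Then there are a reductive group $H$ acting on $Z=(\mathbb P^1)^k$ and an ample linearization $L$ such that the following hold.*

1. *$M\cong Z/\!\!/_LH$. Isomorphism classes of surfaces in $\mathcal M$ correspond bijectively to semistable orbits, and K-polystable surfaces correspond to polystable orbits.*
2. *In type A, $H=\mathrm{PGL}_2\times W$ with $S_l\subset W\subset S_k$ and $l\ge k-3$. The semistable locus is the one given by the explicit weights (4.2).*
3. *In type D, $H$ is a subgroup of $(\mathbb G_m\rtimes\mu_2)\times(\mu_2^k\rtimes S_k)$ containing $\mathbb G_m$ and the Weyl group $W(D_l)$. In particular, $M$ is a finite quotient of a toric variety.*

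For $n\ge35$ the surfaces of [KLW24] lie in a component of type D, and Example 4.4 compares the two descriptions. Next we treat the remaining components.

**Theorem 1.3.** *The components $M$ containing no thin surface have dimension less than $160$ and fall into finitely many isomorphism classes.*

The surfaces in Theorem 1.3 are unbounded (Example 6.4), so the finiteness does not follow from boundedness of K-semistable Fano varieties with volume bounded below [Jia20]. We do not compute $\mathfrak E$, and we do not expect $160$ to be optimal. In type D we determine the linearization only in Example 4.4.

The main point of Theorem 1.2 is that K-semistability makes the fibers of a thin ruling toroidal and the singular points under its horizontal exceptional curves rigid. As in the moduli continuity method of [MM93, OSS16], properness then identifies the quotient. The weights in type A come from the formulas of Ilten and Süß [IS17] for torus actions of complexity one; see also [HHS23]. For Theorem 1.3 we use $|-\lambda K_X|$ with $\lambda$ of order $(K_X^2)^{-1/2}$. These linear systems have bounded degree, although $\lambda$ is unbounded.

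**Organization.** Section 2 collects notation and known results. Section 3 describes thin surfaces, and Section 4 proves Theorem 1.2. Section 5 contains numerical estimates, including the dimension bound. Section 6 proves Theorems 1.3 and 1.1.

## 2. Preliminaries

We work over $\mathbb C$. A del Pezzo surface is a projective klt surface with $-K_X$ ample.

### 2.1. Minimal resolutions

Let $\pi\colon Y\to X$ be the minimal resolution, with exceptional curves $E_i$. Let $A$ denote log discrepancy with respect to $X$. We write
$$P=-\pi^*K_X=-(K_Y+\Delta),\qquad \Delta=\sum e_iE_i,\qquad a_i=A(E_i)=1-e_i,\qquad V=P^2.$$
We also write $P$ for $-K_X$.

We have $a_i\le 2/(-E_i^2)$, and $e_i>0$ unless $E_i$ lies over a Du Val point. Every other curve $C\subset Y$ has $K_Y\cdot C\le-P\cdot C<0$. Hence every other negative curve is a $(-1)$-curve.

On any smooth projective model $Y'$ put $\Delta'=\sum_D(1-A(D))D$ and $P'=-(K_{Y'}+\Delta')$. Then $P'$ is nef, being the pushforward of a nef divisor on a surface. If $Y''\to Y'$ is the blow-up of $y$, with exceptional curve $C$, then
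$$P''\cdot C=2-A(C)-\operatorname{mult}_y\Delta'.\tag{2.1}$$

### 2.2. K-stability and K-moduli

For a divisor $D$ over $X$, let $T(D)$ be its pseudoeffective threshold with respect to $P$. Put $S(D)=V^{-1}\int_0^\infty\operatorname{vol}(P-tD)\,dt$ and $\beta=A-S$.

If $X$ is K-semistable, then $\beta\ge0$ [Fuj19, Li17]. Since $S\ge T/3$ [BJ20], we get
$$T(D)\le3A(D).\tag{2.2}$$
Moreover, by [Liu18], if $X$ is locally $\mathbb C^2/\Gamma$ at some point, with $\Gamma$ containing no reflections, then
$$V\le9/|\Gamma|.\tag{2.3}$$

We have $H^2(X,T_X)=0$, so there are no local-to-global obstructions and $\mathbb Q$-Gorenstein deformations of $X$ are unobstructed [HP10, Proposition 3.1], [ACC+16]. Thus a connected component $\mathcal M$ of the K-moduli stack is smooth and irreducible, and $M$ is a normal projective variety.

Call a singularity *rigid* if it has no nontrivial $\mathbb Q$-Gorenstein deformation. A general member of $\mathcal M$ has only rigid singularities, because a nontrivial deformation lowers the total Milnor number of the index one covers. In particular, it has no Du Val points.

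By Kawamata–Viehweg vanishing, the spaces $R_j=H^0(X,-jK_X)$ form vector bundles on $\mathcal M$.

### 2.3. Finiteness theorems

We use the following results in Section 6.

**Theorem 2.1** ([Sho00], [Bir19, Theorem 1.7]). *There is an integer $N$ such that every del Pezzo surface has a nonzero $b\in R_N$ with $(X,\frac1N\operatorname{div}b)$ log canonical.*

**Theorem 2.2** ([Bir23, Theorem 1.1 and its extension in §4]). *There is an integer $m$ with the following property. Let $X'$ be a projective $\frac23$-lc surface and $D$ a nef and big $\mathbb Q$-divisor with $D-K_{X'}$ pseudoeffective. Suppose that $D$ is the sum of a pseudoeffective integral divisor and an effective divisor whose nonzero coefficients are at least $1$. Then $|\lfloor mD\rfloor|$ defines a birational map.*

**Theorem 2.3** ([BB98]). *Let a connected reductive group act on a normal variety. Among the invariant open subsets with a good quotient, only finitely many are maximal for saturated inclusion. In particular, only finitely many have a projective good quotient.*

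## 3. Thin rulings

In this section $X$ is K-semistable, $f$ is a thin ruling, and $\eta=P\cdot F$. Thus $V>9\eta^2$, and $\eta<1$ by (2.3). Let $E$ be the sum of the horizontal curves $E_i$.

**Lemma 3.1.**

1. *The thin ruling is unique.*
2. *Every divisor $D$ over $Y$ whose center lies in a fiber has $A(D)>\eta$.*
3. *Either $E=E_0+E_\infty$ is a sum of disjoint sections with $a_0+a_\infty=\eta$, or $E$ is a smooth rational bisection with $A(E)=\eta/2$.*

*Proof.* (1) If $F'$ is the fiber of a second thin ruling, then $(F+F')^2\ge2$. The Hodge index theorem gives $2V\le(P\cdot(F+F'))^2<4V/9$, which is absurd.

(2) For $t<V/(2\eta)$ the divisor $P-tF$ has positive square and positive degree on $F$, so it is big. Hence $T(D)\ge V/(2\eta)$, and (2.2) gives $A(D)\ge V/(6\eta)>\eta$.

(3) Let $E_i$ be horizontal, and put $\delta_i=E_i\cdot F$ and $b_i=-E_i^2$. The class $F+(\delta_i/b_i)E_i$ has square $\delta_i^2/b_i$ and $P$-degree $\eta$. By the Hodge index theorem $b_i\ge V/\eta^2>9$, so $e_i>7/9$.

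Now $\sum e_i\delta_i=2-\eta$ lies strictly between $1$ and $2$. This forces $\sum\delta_i=2$ and $\sum a_i\delta_i=\eta$. If two sections met, blowing up an intersection point would give a divisor with $A=\eta$, contrary to (2). ∎

For a line bundle $\mathcal L$ on $E$, the $\mathbb P^1$-bundle $Y_{\mathcal L}=\mathbb P(f_*\mathcal L)$ contains $E$. Every embedding of $E$ in a $\mathbb P^1$-bundle over the base is of this form, with $\mathcal L=\mathcal O(1)|_E$. Let $Y_{\mathcal L}^+$ be obtained by blowing up twice at each ramification point of $E$, so that $E$ and each fiber together have simple normal crossing support. In type A we have $Y^+_{\mathcal L}=Y_{\mathcal L}$.

**Proposition 3.2.** *For some $\mathcal L$ there are birational morphisms $Y^+\to Y\to Y_{\mathcal L}$ over $\mathbb P^1$, where $Y^+$ is obtained from $Y^+_{\mathcal L}$ by repeatedly blowing up a node of the union of $E$ and a reduced fiber. Consequently:*

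1. *The fiber over a degenerate point is a chain, and the two branches of $E$ meet its two ends.*
2. *The cover $E\to\mathbb P^1$ and the degenerate points determine $X$ up to countably many choices.*
3. *In type A, the fiberwise $\mathbb G_m$-action fixing $E$ is regular on $Y$ and on $X$.*

*Proof.* Contract $Y$ to a $\mathbb P^1$-bundle. If the image of $E$ has a singular point, then $Y$ dominates its blow-up. There the strict transform of the fiber misses $E$, since $E\cdot F=2$. Contracting it gives a new bundle, dominated by $Y$, on which the image of $E$ has smaller arithmetic genus. After finitely many steps we obtain $Y\to Y_{\mathcal L}$.

Let $Y^+$ be the minimal smooth surface dominating $Y$ and $Y_{\mathcal L}^+$. Every exceptional curve $C$ of $Y^+\to Y^+_{\mathcal L}$ appears on $Y$, so $A(C)\le1$. Suppose that a step $Y''\to Y'$ of this morphism blows up a point lying on a single fiber component $D$ and not on $E$. By (2.1) and Lemma 3.1(2),
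$$P''\cdot C=1+A(D)-A(C)>\eta.$$
But $P''$ is nef and $C$ lies in a fiber, so $P''\cdot C\le\eta$. Thus every center is a node. Statements (1)–(3) follow, since each step offers finitely many choices over a given point and nodes are $\mathbb G_m$-fixed in type A. ∎

To deform the ruling, we need a bound on the index of a nonrigid point.

**Lemma 3.3.** *Let $\Gamma\subset \mathrm{GL}_2$ be finite without reflections. If $\mathbb C^2/\Gamma$ is not rigid and has Gorenstein index $r$, then $|\Gamma|\ge\frac49r^2$.*

*Proof.* Put $\Gamma_0=\Gamma\cap\mathrm{SL}_2$, so that $|\Gamma|=r|\Gamma_0|$. Choose $g\in\Gamma$ whose determinant $\zeta$ has order $r$. By assumption, $g$ fixes a nonzero vector in the space $T^1$ of first order deformations of $\mathbb C^2/\Gamma_0$. We must show that $r\le\frac94|\Gamma_0|$.

Suppose that $\Gamma_0$ is cyclic of order $s\ge2$. In suitable coordinates $\Gamma_0$ is diagonal and $g$ is diagonal or antidiagonal. So $g$ acts on the surface $xy=z^s$ with $z\mapsto\pm\zeta z$. Up to inversion, its eigenvalues on $T^1$ are $(\pm\zeta)^i$ for $2\le i\le s$. Hence $r\le2s$.

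Otherwise write $g=\zeta^{1/2}g'$ with $g'\in\mathrm{SL}_2$ normalizing $\Gamma_0$. The normalizer modulo $\Gamma_0$ is a subgroup of $S_3$, so $g'$ acts on $T^1$ with order at most $3$. Up to inversion, the scalar $\zeta^{1/2}$ acts with eigenvalues $\zeta^d$, where $d$ runs over the degrees of the corresponding Weyl group. So $r\le3h$, with $h$ the Coxeter number. Finally $h\le\frac34|\Gamma_0|$, because $(h,|\Gamma_0|)$ is $(2s-2,4s-8)$ with $s\ge4$, or $(12,24)$, $(18,48)$, $(30,120)$. ∎

**Proposition 3.4.** *The points of $\pi(E)$ are rigid.*

*Proof.* We claim that each component $E'$ of $E$ has $A(E')\le2\eta/3$. This is clear in type D. In type A, take a $\mathbb G_m$-eigensection of a multiple $jP$ that does not vanish along $E_\infty$. The horizontal part of its divisor is $j\eta E_0$. Hence $T(E_0)\ge\eta$, so $a_0\ge\eta/3$ and $a_\infty\le2\eta/3$. The claim follows by symmetry.

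If $\pi(E')$ has index $r$, then $A(E')\ge1/r$. If this point were not rigid, then (2.3) and Lemma 3.3 would give
$$V\le\frac{81}{4r^2}\le\frac{81}4A(E')^2\le9\eta^2,$$
contrary to thinness. ∎

## 4. K-moduli space in the thin case

Let $\mathcal M$ contain a thin surface. The proof of Theorem 1.2 rests on two lemmas about families. For a thin surface $X$, let $\hat X\to X$ be the minimal resolution of the points of $\pi(E)$ only. The ruling descends to $\hat X$.

**Lemma 4.1.** *All members of $\mathcal M$ are thin, with the same type and the same $\eta$. In a family over a smooth base $S$, the surfaces $\hat X$, the curves $E$ and the rulings form, étale locally on $S$, flat families $\mathcal E\subset\hat{\mathcal X}\to\mathbb P^1_S$.*

*Proof.* Suppose that the fiber over $0\in S$ is thin. By Proposition 3.4 the family is locally trivial near $\pi(E)$. So these points can be resolved simultaneously, giving $\mathcal E\subset\hat{\mathcal X}$.

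On $\hat X_0$ the groups $H^1(\mathcal O)$, $H^2(\mathcal O)$ and $H^1(\mathcal O(F))$ vanish. Therefore $\mathcal O(F)$ and its base point free pencil extend. Nearby fibers are then thin, with the same type and the same $\eta$. Thus the thin locus is open and dense in $\mathcal M$, and these invariants are constant on it.

Any $X\in\mathcal M$ is a limit of thin surfaces. Taking limits of fibers, we find an irreducible curve $C\subset Y$ through a very general point with $P\cdot C\le\eta$. Then $0\le C^2\le\eta^2/V<1$ and $K_Y\cdot C<0$. So $C$ is a smooth rational curve with $C^2=0$, and it defines a thin ruling. ∎

**Lemma 4.2.** *In a family over a smooth pointed curve $(S,0)$, every degenerate point of $X_0$ is a limit of degenerate points of the other fibers.*

*Proof.* Suppose that $p$ is not such a limit. Then $\hat{\mathcal X}$ is a $\mathbb P^1$-bundle over a punctured neighborhood of $(p,0)$. Étale locally, $\mathcal E$ splits as $\mathcal E'+\mathcal E''$.

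The line bundle $\mathcal O(\mathcal E'-\mathcal E'')$ is a pullback over the punctured neighborhood. Since the base is smooth, $\hat{\mathcal X}$ is normal, and the missing fiber has codimension two, it is a pullback over the whole neighborhood. So both branches of $E$ meet the same component of the fiber over $(p,0)$. This contradicts Proposition 3.2(1). ∎

**Proof of Theorem 1.2(1) and (3).** We proceed in four steps.

*Step 1: marked surfaces.* In type A, a *framing* of $X$ is an isomorphism of the base of the ruling with $\mathbb P^1$. In type D, it is an isomorphism $E\cong\mathbb P^1$ taking the covering involution $\iota$ to $s\mapsto-s$. By Lemmas 3.1(1) and 4.1, framings form a torsor $\mathcal F\to\mathcal M$ under $\mathrm{PGL}_2$, respectively $\mathbb G_m\rtimes\mu_2$.

Over a dense open subset of $\mathcal F$, consider the finite étale cover which orders the $k$ degenerate points and, in type D, lifts each of them to $E$. Let $\mathcal U_1$ be the normalization of its closure in $\mathcal F\times Z$. A limit of singular fibers is singular, so $\mathcal U_1\to\mathcal F$ is finite. The projection $\mathcal U_1\to Z$ is equivariant for
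$$H_1=\mathrm{PGL}_2\times S_k,\qquad\text{respectively}\qquad H_1=(\mathbb G_m\rtimes\mu_2)\times(\mu_2^k\rtimes S_k).$$

Since $\mathcal U_1\to\mathcal M$ is affine, $\mathcal U_1$ has a normal good moduli space $U_1$, affine over $M$ [Alp13, §4]. As $\mathcal M$ is normal, $U_1/\!\!/H_1=M$. Let $U$ be a connected component of $U_1$ and $H$ its stabilizer. Then $U$ is a variety with good quotient $U/\!\!/H=M$, and we have an equivariant morphism $\phi\colon U\to Z$.

*Step 2: $\phi$ is an open immersion.* By Lemma 4.2, every degenerate point of a surface over $z\in Z$ is given by a coordinate of $z$. By Proposition 3.2(2), the fibers of $\phi$ are countable, hence finite.

Now take a general point of $U$, with image $z$. Keep $\mathcal L$ and the pattern of blow-ups and contractions from Proposition 3.2, and let $z$ move. This gives a $\mathbb Q$-Gorenstein family $X(z)$ of marked surfaces. It is K-semistable on a dense open subset of $Z$, by openness of K-semistability. Thus $\phi$ has a rational section, so it is birational. By Zariski's main theorem it is an open immersion.

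*Step 3: $U$ is a semistable locus.* We follow Mumford's converse to the construction of quotients [MFK94, §1.4]. Choose linearly equivalent very ample divisors on $M$ with empty intersection, and let $D_i$ be the closures in $Z$ of their pullbacks. After adding effective $H$-invariant divisors supported in $Z\setminus U$, we may assume two things: the $D_i$ differ by divisors of $H$-invariant functions, and each $D_i$ contains every divisorial component of $Z\setminus U$. They then define invariant sections of one $H$-linearized line bundle $L$.

The open set $U\setminus D_i$ is affine, so its complement in $Z$ has pure codimension one. Hence $U\setminus D_i=Z\setminus D_i$. It follows that $L$ has positive degree on every factor of $Z$, so it is ample. It also follows that $U$ is a saturated open subset of $Z^{ss}(L)$. Thus $M$ is open in $Z/\!\!/_LH$. Since $M$ is proper, $M=Z/\!\!/_LH$ and $U=Z^{ss}(L)$.

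*Step 4: orbits and the Weyl group.* A vertical vector field on $Y$ tangent to $E$ is determined by its weight on the normal bundle of $E$. This weight is a regular function on $E$, with opposite values at the two points of a general fiber. Therefore all stabilizers of $\mathcal U_1$ have dimension $1$ in type A and $0$ in type D. By [Alp13, Proposition 9.1], $\mathcal U_1\to U_1$ is bijective. So points of $\mathcal M$ correspond to $H$-orbits in $U$, and closed points to closed orbits. This proves (1).

A nodal fiber arises by blowing up one point $q\in E$. The blow-up of $Y_{\mathcal L}$ at $q$ is the blow-up of $Y_{\mathcal L(-q)}$ at the other point of $E$ in the same fiber. We may therefore take all these centers on $E_0$ in type A, and at the marked points in type D. The framed surface $X(z)$ is then unchanged by permutations of the nodal coordinates, so $S_l\subset H$.

In type D, replacing two centers by their conjugates twists $\mathcal L$ by a line bundle of even degree. This is a pullback from the base and does not change $Y_{\mathcal L}$. Hence $W(D_l)\subset H$, which proves (3). ∎

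We now compute the weights in type A. Choose a rational function $\chi$ whose horizontal divisor is $E_0-E_\infty$. For a curve $D\subset X$ lying over $p\in\mathbb P^1$, let $\kappa_D$ be its multiplicity in the fiber and put $v_D=\operatorname{ord}_D\chi$. For $u\in I=[-a_0,a_\infty]$ set
$$\psi_p(u)=\max_{D\text{ over }p}\Big(1-\frac{1+uv_D}{\kappa_D}\Big),\qquad \rho(u)=2-\sum_p\psi_p(u),\tag{4.1}$$
$$w_p=\frac2V\int_I\psi_p(u)\rho(u)\,du.\tag{4.2}$$
Let $w_1,\dots,w_k$ be the weights of the ordered degenerate points of the general surface $X(z)$.

**Lemma 4.3.** *Let $X$ be of type A, corresponding to $z\in U$. Then $w_i>0$ for all $i$, and $w_p=\sum_{z_i=p}w_i$ for all $p$. For each curve $D\subset X$ over $p$,*
$$\beta(D)=\kappa_D\Big(\frac12\sum_iw_i-w_p\Big).$$

*Proof.* The computation follows [IS17]. Eigenvectors in $R_j$ have the form $\sigma=g\chi^{ju}(\chi\partial_\chi)^j$, where $ju\in\mathbb Z$ and $g$ is a rational section of $T_{\mathbb P^1}^{\otimes j}$. As a section of $jP$, it has
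$$\operatorname{ord}_{E_0}\sigma=j(a_0+u),\qquad \operatorname{ord}_{E_\infty}\sigma=j(a_\infty-u),$$
$$\operatorname{ord}_D\sigma=\kappa_D(\operatorname{ord}_pg-j)+juv_D+j.$$
So $\sigma$ is regular exactly when $\operatorname{ord}_pg\ge j\psi_p(u)$ for all $p$.

Both endpoints of $I$ occur as weights, because $P$ is semiample. Hence the concave function $\rho$ is nonnegative on $I$, and $d\nu=2V^{-1}\rho\,du$ is the limiting probability distribution of weights. In particular $\rho>0$ in the interior of $I$.

We get $\beta(E_\infty)=-\beta(E_0)=\int u\,d\nu$, so this integral vanishes. Thus $w_p$ is independent of $\chi$, and it is zero for a smooth fiber. Averaging $\operatorname{ord}_D$ gives
$$S(D)=1+\kappa_D\Big(w_p-1+\frac12\int\rho\,d\nu\Big)=1+\kappa_D\Big(w_p-\frac12\sum_qw_q\Big).$$

If a degenerate fiber is nonreduced, a component of maximal multiplicity adjacent to one of smaller multiplicity is a $(-1)$-curve. Then $w_p\ge\psi_p(0)\ge\frac12$ by convexity. If the fiber is reduced, its two ends are $(-1)$-curves with different $v_D$. Then $\psi_p(0)=0$ and $\psi_p$ has a corner at $0$, so again $w_p>0$.

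Finally, write $X$ as a limit of general marked surfaces $X_t$, and choose $\chi$ on the family. The limit of each weight space of $R_j(X_t)$ lies in the corresponding weight space of $R_j(X)$. The total dimensions agree, so equality holds. Therefore the fixed divisors $\sum_p\lceil j\psi_p(u)\rceil p$ of the nonzero weight spaces specialize. Letting $j\to\infty$, we see that the functions $\psi_p$ add when points collide (compare [IV12]). Hence so do the weights. ∎

**Proof of Theorem 1.2(2).** We have already seen that $S_l\subset W$. A general member has no Du Val points, so each of its reduced degenerate fibers is nodal. The other degenerate fibers have $\psi_p(0)\ge\frac12$. Since $\rho(0)>0$, there are at most three of them.

By Lemma 4.3, $U\subset Z^{ss}(w)$. Let $X$ be K-polystable, with configuration $z$. If $z$ is not $w$-stable, then $\beta(D)=0$ for a vertical curve $D$. The criterion of [IS17], in the form recalled in [KLW24, §2.2], then shows that $X$ is toric. So a one-dimensional torus acts nontrivially on the base and fixes $z$. Thus $z$ is supported at two points and is $w$-polystable.

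Hence closed orbits of $U$ are closed in $Z^{ss}(w)$. The map $U/\!\!/\mathrm{PGL}_2\to Z/\!\!/_w\mathrm{PGL}_2$ is proper and dominant, so $U$ contains all closed orbits of $Z^{ss}(w)$. Being open and invariant, $U$ equals $Z^{ss}(w)$. ∎

**Example 4.4.** Let $X$ be a general hypersurface
$$t^2+z^2y+azx^{n+4}+\sum_{i=0}^{n+3}a_ix^{2n+6-2i}y^i=0$$
in $\mathbb P(1,2,n+2,n+3)$. It is K-stable [KLW24]. It has one point of type $\frac1{n+2}(1,1)$, and its other singularities are Du Val. The pencil $[x^2:y]$ gives a ruling with $\eta=V=4/(n+2)$. For $n\ge35$ it is thin of type D, with branch points $x=0$ and $y=0$.

A general member of its component has only the first singularity. By Proposition 3.2, its resolution is the blow-up of $Y_{\mathcal L}$ at general points of $E$. Since $E^2=4$ on $Y_{\mathcal L}$, there are $k=l=n+6$ of them. This construction is invariant under $S_k$ and under $s\mapsto1/s$, so $L$ is too. Hence a configuration is semistable exactly when at most $k/2$ points lie at $0$ and at most $k/2$ lie at $\infty$.

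For $X$ itself, $n+4$ of the points lie over the roots of $a^2-4\sum a_i\xi^{i+1}$, where $\xi=y/x^2$, and the other two lie over $x=0$. For configurations of this form, GIT polystability is precisely the condition on the coefficients in [KLW24, Theorem 1.1].

## 5. Computations on the minimal resolution

In this section $X$ is K-semistable and not thin.

Run a $K_Y$-minimal model program with scaling of $P$. It gives a morphism $g\colon Y\to Y_0$, where $Y_0$ is $\mathbb P^2$ or a Hirzebruch surface $\mathbb F_e$. It also gives a number $\tau>0$ such that $P_0=g_*P$ satisfies
$$P_0\equiv-\tau K_{Y_0}\ \text{ on }\mathbb P^2,\qquad P_0\equiv-\tau K_{Y_0}+cF,\quad c\ge0,\ \text{ on }\mathbb F_e.$$
Let $p_1,p_2,\dots$ be the successive centers of $g$, and $C_j$ the total transforms of their exceptional curves. The scaling parameters $m_j$ satisfy
$$P=g^*P_0-\sum m_jC_j,\qquad\tau\ge m_1\ge m_2\ge\cdots>0.$$

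**Lemma 5.1.**

1. *We have $\sqrt V/6\le\tau\le1$, and $P-\tau\Delta$ is pseudoeffective.*
2. *Every divisor $D$ over $X$ has $A(D)\ge\tau/3$.*
3. *If $m_j<\tau/3$, then $p_j$ is a singular point of the image of $\sum E_i$.*
4. *If $Y_0=\mathbb P^2$, then $\sum m_j<9\tau$. If $Y_0=\mathbb F_e$, then $\sum m_j(2\tau-m_j)<44\tau^2$, $P_0^2<80\tau^2$ and $e\le19$.*

*In particular, fewer than $80$ of the $m_j$ are at least $\tau/3$.*

*Proof.* The divisor
$$(1-\tau)P-\tau\Delta=P+\tau K_Y=g^*(P_0+\tau K_{Y_0})+\sum(\tau-m_j)C_j\tag{5.1}$$
is pseudoeffective. So $\tau\le1$, with $\Delta=0$ in case of equality, and $P-\tau\Delta$ is pseudoeffective. On $\mathbb P^2$ we have $V\le9\tau^2$. On $\mathbb F_e$ we have $P\cdot F=2\tau$, so $V\le36\tau^2$ because $X$ is not thin. This proves (1).

By (5.1) and (2.2), $\tau(1-a_i)\le3a_i(1-\tau)$, so $a_i\ge\tau/3$. Since $(Y,\Delta)$ is log smooth, (2) follows. If the image of $\sum E_i$ has multiplicity at most one at $p_j$, then (2.1) and (2) give $m_j\ge\tau/3$. This is (3).

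For (4) we use the two formulas
$$V=P_0^2-\sum m_j^2,\qquad V=-K_Y\cdot P=-K_{Y_0}\cdot P_0-\sum m_j.$$
The second settles the case of $\mathbb P^2$. On $\mathbb F_e$ we have $P_0^2=8\tau^2+4c\tau$ and $-K_{Y_0}\cdot P_0=8\tau+2c$. Eliminating $c$ gives
$$\sum m_j(2\tau-m_j)=8\tau^2+(1-2\tau)V<44\tau^2.$$
As $m_j\le\tau$, we get $P_0^2=V+\sum m_j^2<80\tau^2$. Finally, $P_0$ is nonnegative on the negative section, which gives $P_0^2\ge4e\tau^2$. ∎

**Proposition 5.2.** *If $\mathcal M$ contains no thin surface, then $\dim M<160$.*

*Proof.* Assume that $\dim M>0$, and let $X$ be very general. There are only countably many toric surfaces, so the K-polystable degeneration of $X$ is not toric. Its automorphism group is reductive of rank at most one. By semicontinuity $h^0(T_X)\le3$. The singularities of $X$ are rigid, so $\dim M\le h^1(T_X)$.

Put $\mathcal T=T_Y(-\log\sum E_i)$. Then $\pi_*\mathcal T=T_X$ [BW74]. The Leray spectral sequence gives $h^1(T_X)\le h^1(\mathcal T)$ and $h^2(\mathcal T)=0$. It therefore suffices to show that
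$$-\chi(\mathcal T)=10-2K_Y^2+\sum_i(-K_Y\cdot E_i-1)\le156.$$

Omit from the sum the $(-2)$-curves not contracted by $g$. This only increases it. Intersecting (5.1) with an omitted curve shows that it passes only through points $p_j$ with $m_j=\tau$.

Let $D$ be the sum of the remaining $E_i$, and $\mu_j$ the multiplicity of its image at $p_j$. Following the expression through the blow-ups gives
$$-\chi(\mathcal T)\le10-2K_{Y_0}^2+\sum_{C\subset g_*D}(-K_{Y_0}\cdot C-1)+\sum_j(2-\mu_j).\tag{5.2}$$
If $m_j<\tau$, then $m_j<1$, so $\mu_j\ge1$ by (2.1). If $m_j<\tau/3$, then $\mu_j\ge2$ by Lemma 5.1(3). Also, each component of $g_*D$ has coefficient at least $\frac13$ in $g_*\Delta=-K_{Y_0}-P_0$.

On $\mathbb P^2$, the first sum in (5.2) is at most $27$. The second is at most $\sum3m_j/\tau<27$.

On $\mathbb F_e$, we have $-K_{Y_0}\cdot g_*\Delta\le8$. Only the negative section can have negative anticanonical degree, and that degree is at least $-17$. So the first sum is at most $3(8+17)=75$. Moreover $2-\mu_j\le2m_j(2\tau-m_j)/\tau^2$ for every $j$, so the second sum is at most $87$. The total is at most $-6+75+87=156$. ∎

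## 6. K-moduli space in the non-thin case

In this section $\mathcal M$ contains no thin surface, and *bounded* means bounded independently of $\mathcal M$. With $N$ and $m$ as in Theorems 2.1 and 2.2, put
$$\epsilon=\sqrt V/18,\qquad\lambda_0=m\lceil2/\epsilon\rceil,\qquad\lambda=4\lambda_0.$$
Then $\lambda^2V$ is bounded. By Lemma 5.1, every $X\in\mathcal M$ has $\tau\ge3\epsilon$ and is $\epsilon$-lc. The proof of Theorem 1.3 requires three lemmas on $R_\lambda$ and $R_N$.

**Lemma 6.1.** *For every $X\in\mathcal M$, the number $\lambda\tau$ is bounded and $|\lambda P|$ defines a birational map. This map contracts no rational curve $C\subset X$ with $P\cdot C\ge\epsilon$.*

*Proof.* Let $X'\to X$ extract the curves $E_i$ with $e_i\ge\frac13$, and let $E'$ be their sum. Then $X'$ is $\frac23$-lc and $-K_{X'}$ is pseudoeffective. For an integer $j\ge6/\tau$, the divisor $jP-2E'$ is pseudoeffective by Lemma 5.1(1). So Theorem 2.2 applies to
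$$jP=(\lfloor jP\rfloor-E')+(\{jP\}+E'),$$
and $|mjP|$ is birational. In particular $|\lambda_0P|$ and $|\lambda P|$ are birational. Taking $j=\lceil6/\tau\rceil\le7/\tau$ gives $(7m/\tau)^2V\ge1$, so $\lambda\tau$ is bounded.

Choose $f_0,f_1,f_2\in R_{\lambda_0}$ with algebraically independent ratios. Let $D\in|(3\lambda_0-1)P|$ be the divisor of their Jacobian $f_0^3\,d(f_1/f_0)\wedge d(f_2/f_0)$. If $C\not\subset D$, then $C$ is not contracted.

Otherwise let $c\ge1$ be the coefficient of $C$ in $D$. On a log resolution of $(X,D)$, let $\Lambda$ be the pullback of $(\lambda+1)P-D/c$. It is nef and big, and its coefficient along $C$ is an integer. Thus
$$\lceil\Lambda\rceil\cdot C\ge\Lambda\cdot C\ge(\lambda_0+2)\epsilon>2.$$
By Kawamata–Viehweg vanishing, $H^0(K+C+\lceil\Lambda\rceil)$ surjects onto $H^0(C,K_C+\lceil\Lambda\rceil|_C)$, which has dimension at least two. The pushforward of $K+C+\lceil\Lambda\rceil$ to $X$ is at most $\lambda P$. So two elements of $R_\lambda$ have nonconstant ratio on $C$. ∎

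We regard elements of $R_N$ as rational tensors, so that they make sense on every birational model.

**Lemma 6.2.** *Fix a function field. Among its models $X$ belonging to $\mathcal M$, at most countably many have a given map $|\lambda P|$ and a given space of tensors $R_N$.*

*Proof.* Choose $b\in R_N$ as in Theorem 2.1, and put $B=\frac1N\operatorname{div}b$ on each model. The log discrepancies of $(X,B)$ depend only on $b$, so this pair is lc for all the models $X$ in question. Fix a smooth projective model $\Sigma$ on which the given map is a morphism and $B_\Sigma$ has simple normal crossing support.

Given $X$, repeatedly blow up those centers on $\Sigma$ of curves of $X$ that are points. This yields $\Sigma'\to\Sigma$ and a morphism $\Sigma'\to X$. We claim that all centers are nodes of the reduced total transform of $\operatorname{Supp}B_\Sigma$.

Curves of $X$ have log discrepancy at most one for $(X,B)$. So a first center which is not a node lies on exactly one component $D$, and $D$ has coefficient one. The exceptional curve has coefficient zero. For the same reason, each later center over this point is the intersection of $D$ with the latest exceptional curve.

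The last such curve $C$ is a rational curve of $X$. It is not contained in $B$, and it meets $D$ on $\Sigma'$. Pulling back $B\sim_{\mathbb Q}P$ from $X$, we get
$$P\cdot C\ge\operatorname{ord}_D(B)=A(D)\ge\epsilon.$$
Since $C$ is contracted on $\Sigma$, this contradicts Lemma 6.1.

There are therefore countably many possibilities for $\Sigma'$. Each has countably many negative curves, and $X$ is obtained by contracting finitely many of them. ∎

**Lemma 6.3.** *There is a finite list of smooth projective families of surfaces $\mathcal Y\to Q$ over irreducible varieties, each equipped with a family of linear systems and a family of subspaces of $H^0(-NK_{\mathcal Y_q})$, with the following property. For every $\mathcal M$, some member of the list admits a dominant rational map $Q\dashrightarrow\mathcal M$, $q\mapsto X_q$, and a family of birational maps $\mathcal Y_q\dashrightarrow X_q$ identifying these data with $|\lambda P|$, up to fixed part, and $R_N$ for general $q$.*

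*Proof.* Let $X$ be general and $D=\sum E_i$. All $e_i$ are positive, so $D$ is contained in a member of $|-NK_Y|$ by Theorem 2.1. Since $Y_0$ is $\mathbb P^2$ or $\mathbb F_e$ with $e\le19$, the pair $(Y_0,g_*D)$ is bounded.

Blow up the fewer than $80$ points $p_j$ with $m_j\ge\tau/3$. Then blow up non-nodal singular points of the image of $D$ until none remains. This gives a bounded pair $(Y_1,D_1)$ with $D_1$ nodal, and $Y$ dominates $Y_1$. By Lemma 5.1(3), the morphism $Y\to Y_1$ only blows up nodes of the reduced total transform of $D_1$.

By Lemmas 5.1 and 6.1, the class of $\lambda P_1$ is bounded, where $P_1$ is the pushforward of $P$. Hence so are the classes of $\lfloor\lambda P_1\rfloor$ and $\lfloor NP_1\rfloor$. After stratification and étale base change, the pairs $(Y_1,D_1)$ with these two line bundles are fibers of finitely many families $\mathcal Y\to Q$ over smooth irreducible bases. We may assume that $D_1$ is equisingular in each family, and that its components, nodes and branches are labeled.

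The spaces $R_\lambda$ and $R_N$ are cut out in the sections of these line bundles by inequalities for monomial valuations at the nodes. Whether a section satisfies them depends only on its Newton polygons at the nodes. Only finitely many polygons occur: the multiplicities along the branches are bounded, and so are the intersection numbers of the residual curve with the branches. So there are finitely many possibilities for the two subspaces over the generic point of $Q$. These form our list.

Given $X$, perform the same blow-ups of nodes and the same contractions in the family containing $(Y_1,D_1)$. By openness of K-semistability, we get a rational map $Q\dashrightarrow\mathcal M$ whose image contains $X$. There are countably many such maps, and their images cover a dense open subset of $\mathcal M$. So one of them is dominant. ∎

**Proof of Theorem 1.3.** The dimension bound is Proposition 5.2. For finiteness, we may restrict to components sharing one member $\mathcal Y\to Q$ of the list in Lemma 6.3. Then $r=\dim R_\lambda$ and $r'=\dim R_N$ are fixed. Put $G=\mathrm{PGL}_r\times\mathrm{GL}_{r'}$.

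Let $U_{\mathcal M}\to\mathcal M$ be the $G$-torsor of choices of a basis $(f_i)$ of $R_\lambda$ up to scalar and a basis $(b_j)$ of $R_N$. It has trivial stabilizers because $|\lambda P|$ is birational. It is cohomologically affine over $M$, hence affine over $M$ [Alp13, Proposition 3.3]. So $U_{\mathcal M}$ is a smooth variety with good quotient $M$.

Let $U^\circ_{\mathcal M}$ be the open subset where $u=f_1/f_0$ and $v=f_2/f_0$ are algebraically independent. Its translates under permutations of the $f_i$ cover $U_{\mathcal M}$. For $y\in U^\circ_{\mathcal M}$, consider the rational functions
$$f_i/f_0,\qquad b_j\cdot(du\wedge dv)^N,\tag{6.1}$$
and let $\Sigma_y$ be the closure of their image in affine space. By Lemma 6.2, $\Sigma_y$ determines $y$ up to countably many choices.

*Step 1: there are finitely many function fields.* Let $\tilde Q$ be the analogous $G$-torsor over a dense open subset of $Q$. Lemma 6.3 embeds $\mathbb C(U_{\mathcal M})$ equivariantly in $\mathbb C(\tilde Q)$. Let $\mathbb K_0\subset\mathbb C(\tilde Q)$ be the field of definition over $\mathbb C$ of the generic surface $\Sigma_y$. It is independent of $\mathcal M$ and contained in $\mathbb C(U_{\mathcal M})$.

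By the countability just noted, $\mathbb C(U_{\mathcal M})$ is algebraic over $\mathbb K_0$. The algebraic closure of $\mathbb K_0$ in $\mathbb C(\tilde Q)$ is a finite extension, so it has finitely many intermediate fields. We may thus assume that all $U_{\mathcal M}$ have the same function field $\mathbb K$, with the same $G$-action.

*Step 2: finitely many of the $U_{\mathcal M}$ contain all the local rings.* Let $J_{\mathcal M}$ be the open subset of the universal surface over $U^\circ_{\mathcal M}$ where the surface is smooth, $f_0\ne0$, and $u,v$ are étale coordinates. It is smooth and surjective over $U^\circ_{\mathcal M}$. Its function field is generated over $\mathbb K$ by the functions (6.1), so it is independent of $\mathcal M$.

Map $J_{\mathcal M}$ to an affine space by the Taylor coefficients of the functions (6.1) with respect to $u,v$, from order zero up to a fixed large order. Using the Jacobian of $f_0,f_1,f_2$, we can write each of these functions as an element of $R_{3N\lambda}$ divided by $f_0^{3N}$. Since $\lambda^2V$ is bounded, each satisfies a polynomial relation with $u,v$ of bounded degree.

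A nonzero power series satisfying such a relation has bounded vanishing order, since it divides the constant term of its minimal polynomial. The same applies to a difference of two such series. Hence, for a large order independent of $\mathcal M$, the Taylor coefficients determine the functions, and therefore $\Sigma_y$. So our map is quasi-finite.

By Zariski's main theorem, all $J_{\mathcal M}$ are open subsets of one variety, namely the normalization of the closure of the image in their common function field. Finitely many of them cover their union.

If $x\in J_{\mathcal M}$ lies over $y$, then faithful flatness gives $\mathcal O_{U_{\mathcal M},y}=\mathcal O_{J_{\mathcal M},x}\cap\mathbb K$. Applying permutations of the $f_i$, we conclude that every local ring of every $U_{\mathcal M}$ is a local ring of one of finitely many of them.

*Step 3: conclusion.* Glue the $U_{\mathcal M}$ along the open subsets where their local rings agree. The result is a smooth irreducible $G$-scheme $\mathbb U$. It is of finite type by Step 2, but it may not be separated.

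Let $\Gamma_1,\dots,\Gamma_s$ be the irreducible components of the boundary of the diagonal in $\mathbb U\times\mathbb U$. An open subset of $\mathbb U$ is separated exactly when, for each $i$, it misses one of the two projections of $\Gamma_i$. Group the $U_{\mathcal M}$ according to which projections they miss. There are finitely many groups, and the union of each group is a smooth separated $G$-variety. By Theorem 2.3, it contains only finitely many invariant open subsets with projective good quotient. Hence there are finitely many possibilities for $M=U_{\mathcal M}/\!\!/G$. ∎

**Proof of Theorem 1.1.** The first statement follows from Theorems 1.2 and 1.3, with $G$ the identity component of $H$ and $W=H/G$.

For the second, a quotient $(\mathbb P^1)^k/\!\!/_LG$ without stable points is a point. Otherwise it has dimension $k-3$ or $k-1$. For fixed $k$ there are finitely many semistable loci and finitely many possible groups $H$. ∎

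**Example 6.4.** Let $r=j^2+j+1$, and let $\mu_r$ act on $\mathbb P^2$ with weights $(0,1,j+1)$. The action is free in codimension one, so the quotient is a K-polystable toric surface of volume $9/r$. It has an automorphism of order three permuting the coordinates.

A thin ruling would be unique, hence toric and invariant under this automorphism. This is impossible, because the automorphism preserves no line in the character lattice. So Theorem 1.3 covers infinitely many components, with volumes tending to zero.
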